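\documentclass[11pt]{amsart}
\usepackage[hmargin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\charge}{charge}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cw}{c}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\TR}{\mathit{TR}}

\title{The Tamari lower bound for the trivariate coinvariant ring}
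\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haiman conjectured that the coinvariant ring of $S_n$ in three sets of variables has dimension $2^n(n+1)^{n-2}$. Bergeron and Pr\'eville-Ratelle conjectured that it is the sign twist of the permutation representation on labelled Tamari intervals. We prove that the ring contains this representation for every $n$, together with the same statement for the higher trivariate spaces and $m$-Tamari intervals. We also show that a deformation of the ring by first order differential operators has exactly the conjectured character. Its bigraded Hilbert series is a sum of Tutte polynomials indexed by charge words. The upper bound for the undeformed ring remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_n$ act on $\CC[\bx]=\CC[x_1,\dots,x_n]$ by permuting subscripts. The \textit{coinvariant ring} is the quotient by the invariants of positive degree, and it has dimension $n!$. One of its bases consists of the descent monomials of Garsia--Stanton \cite{GS}. Hanada \cite{Han} writes these as \textit{charge monomials} $\bx^{\cw(w)}$, $w\in S_n$. In this form, the Carlsson--Chou basis \cite{CC} of the Garsia--Procesi ring displays the graded character of that ring.

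With two sets of variables, the coinvariant ring has dimension $(n+1)^{n-1}$ by a theorem of Haiman \cite{H02}. The same monomials govern this ring: in the basis of Carlsson--Oblomkov \cite{CO}, each of them is multiplied by a family of monomials in the second set of variables.

This paper is about three sets of variables. Let $I\subset\CC[\bx,\by,\bz]$ be the ideal generated by the diagonal invariants of positive degree, and let
\[\TR_n=\CC[\bx,\by,\bz]/I\]
be the \textit{trivariate coinvariant ring}. In 1994, on the basis of computations for small $n$, Haiman \cite{H94} proposed that $\dim\TR_n=2^n(n+1)^{n-2}$. Bergeron and Pr\'eville-Ratelle \cite{BPR} extended the conjecture to the spaces
\[\TR_n^{(m)}=\sgn^{m-1}\otimes\,\mathcal A^{m-1}/I\mathcal A^{m-1},\qquad m\geq1,\]
where $\mathcal A$ is the ideal generated by the alternating polynomials. Thus $\TR_n^{(1)}=\TR_n$. They predicted that the character of $\TR_n^{(m)}$ at a permutation of cycle type $\lambda$ is
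\begin{equation}\label{eq:chi}
\chi_n^{(m)}(\lambda)=(-1)^{n-\ell(\lambda)}(mn+1)^{\ell(\lambda)-2}\prod_{i}\binom{(m+1)\lambda_i}{\lambda_i}.
\end{equation}

The combinatorial side of this prediction is understood. Bousquet-M\'elou, Chapuy and Pr\'eville-Ratelle \cite{BCP} proved that \eqref{eq:chi} is the sign twist of the permutation character on labelled intervals of the $m$-Tamari lattice. On the algebraic side, components of low degree were determined by Bergeron \cite{Ber}, but to our knowledge neither inequality in the conjecture was known for general $n$. The geometric proof for two sets of variables does not carry over, because the Hilbert scheme of points in $\CC^3$ is singular. We prove one of the two inequalities, for all $m$ and $n$ and in every isotypic component.

\begin{thmA}
For all $m,n\geq1$, the space $\TR_n^{(m)}$ contains an $S_n$-module with character $\chi_n^{(m)}$. In particular,
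\[\dim\TR_n\geq 2^n(n+1)^{n-2},\qquad \dim\TR_n^{(m)}\geq(m+1)^n(mn+1)^{n-2}.\]
\end{thmA}

We do not prove the opposite inequality. We do obtain equality after a deformation. For $f\in\CC[x,y,z]$, write $f_j=f(x_j,y_j,z_j)$. By Weyl's theorem on polarized power sums, $I$ is spanned by the polynomials $\sum_jf_jg$, where $f$ has no constant term and $g$ is arbitrary. Put
\begin{equation}\label{eq:D}
D_f(g)=\sum_{j=1}^n\Bigl(1-\frac{\partial}{\partial z_j}\Bigr)(f_j\,g),
\end{equation}
and let $Q_n$ be the quotient of $\CC[\bx,\by,\bz]$ by the span of the $D_f(g)$. Rescaling $\bz$ multiplies the derivatives in \eqref{eq:D} by any nonzero constant. Hence $Q_n$ is the general member of a one-parameter family whose special member is $\TR_n$.

To a word $a\in\NN^n$ we attach a graph $\Gamma(a)$ on $\{0,1,\dots,n\}$. It has an edge $\{0,i\}$ when $a_i=0$, and an edge $\{i,j\}$ when $1\leq i<j$ and $a_j-a_i\in\{0,1\}$. Let $T_\Gamma$ denote the Tutte polynomial, and let $q$ and $t$ record the degrees in $\bx$ and $\by$.

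\begin{thmB}
The $S_n$-module $Q_n$ has character $\chi_n^{(1)}$, and so has dimension exactly $2^n(n+1)^{n-2}$. It is isomorphic to a bigraded $S_n$-submodule of $\TR_n$, and
\[\Hilb_{q,t}(Q_n)=\sum_{w\in S_n}q^{\charge(w)}\,T_{\Gamma(\cw(w))}(1,t).\]
\end{thmB}

Each charge monomial thus contributes the number of spanning trees of its graph. Theorem A also bounds the antisymmetric parts. For a composition $\gamma$ of $n$, let $N_\gamma$ be the antisymmetrizer of the Young subgroup $S_\gamma$.

\begin{corC}
For every composition $\gamma=(\gamma_1,\dots,\gamma_l)$ of $n$,
\[\dim N_\gamma\TR_n^{(m)}\geq(mn+1)^{l-2}\prod_{i=1}^l\frac{1}{mn+1+\gamma_i}\binom{(m+1)(mn+1+\gamma_i)}{\gamma_i}.\]
In particular, the multiplicity of the sign representation is at least the number of intervals in the $m$-Tamari lattice.
\end{corC}

The main step is to eliminate $\bz$ by integrating over the $n!$ chambers of the positive orthant. By the divergence theorem, this maps the deformed quotient onto a module over $\CC[\bx,\by]$. We resolve that module by ideals of diagonals in $(\CC^2)^n$, whose characters are known from the work of Haiman \cite{H01,H02} and Carlsson--Mellit \cite{CM}.

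Several ingredients have precedents. Lower bounds by deformation are used by Garsia--Procesi \cite{GP} and, for two sets of variables, by Gordon \cite{Gor}. Deformations of power sums by first order operators were studied by Hivert--Thi\'ery \cite{HT}. Our resolution is an analogue of the cellular resolutions of $G$-parking function ideals \cite{PS,DS}. The passage from a ratio of series to algebraic equations in Section \ref{sec:character} is familiar from quiver moduli \cite{Rei}.

Section \ref{sec:background} collects definitions and the character formula that we quote. In Section \ref{sec:origin} we adapt that formula to polynomials which also vanish when a point lies at the origin. Section \ref{sec:chamber} introduces the chamber module and compares it with $\TR_n^{(m)}$. We resolve it in Section \ref{sec:resolution} and find its character in Section \ref{sec:character}, which completes the proofs of Theorems A and B. Section \ref{sec:antisym} treats the antisymmetric part.

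\section{Background}\label{sec:background}

Throughout, $m\geq1$ is fixed and $\NN=\{0,1,2,\dots\}$. The word \textit{bigraded} refers to the degrees in $\bx$ and $\by$.

\subsection{Charge words and graphs}

The \textit{charge word} $\cw(w)$ of $w\in S_n$ is obtained by labelling the letters of $w$. The letter $1$ has label $0$. If $i$ has label $h$, then $i+1$ has label $h+1$ when it lies to the right of $i$, and label $h$ otherwise. The sum of the labels is $\charge(w)$.

\begin{lemma}\label{lem:connected}
The map $w\mapsto\cw(w)$ is a bijection from $S_n$ to the set of $a\in\NN^n$ for which $\Gamma(a)$ is connected.
\end{lemma}

\begin{proof}
We recover $w$ from $\cw(w)$ by numbering the $0$'s from right to left, then the $1$'s from right to left, and so on. Hence $a$ is a charge word if and only if it contains a $0$ and, for $1\leq h\leq\max a$, some $h$ lies to the right of some $h-1$ (compare \cite[Section 2.4]{Han}). In $\Gamma(a)$, the positions with a given label form a clique, and the vertex $0$ is joined to the clique of label $0$. All other edges join consecutive labels. The cliques of labels $h-1$ and $h$ are joined exactly when some $h$ lies to the right of some $h-1$.
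\end{proof}

For a graph $\Gamma$ on $\{0,\dots,n\}$ we use the specialization
\begin{equation}\label{eq:tutte}
T_\Gamma(1,t)=\sum_H(t-1)^{|H|-n},
\end{equation}
where $H$ runs over the sets of edges that connect all $n+1$ vertices. We read this as $0$ when $\Gamma$ is disconnected. At $t=1$ it counts spanning trees.

\subsection{Symmetric functions}

We use the notation of \cite[Chapter 7]{EC2}, and write $\Frob_{q,t}(V)$ for the Frobenius character of a bigraded $S_n$-module $V$. We evaluate symmetric functions in variables $u_0,\dots,u_{r-1}$, where $r$ is arbitrary. The coefficient of $u_{c_1}\cdots u_{c_n}$ in $\Frob_{q,t}(V)$ is the Hilbert series of the invariants in $V$ of the stabilizer of the word $c_1\cdots c_n$. Induction from Young subgroups corresponds to multiplication. We put $(t;t)_k=(1-t)(1-t^2)\cdots(1-t^k)$.

\subsection{The ideal of the diagonals}

In $\CC[\bx,\by]$, define
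\[L_{ij}=(x_i-x_j,\,y_i-y_j)^m\quad(1\leq i<j\leq n),\qquad L_{0j}=(x_j,y_j),\]
\[J_n=\bigcap_{1\leq i<j\leq n}L_{ij},\qquad \tilde J_n=\bigcap_{0\leq i<j\leq n}L_{ij}.\]
An empty intersection is the whole ring, and we set $L_{ji}=L_{ij}$.

A \textit{site} is an integer $p=ra+c\geq0$, where $0\leq c<r$. We call $a$ its \textit{level} and $c$ its \textit{letter}, and we put $v_p=q^au_c$. For two sites, let
\[\kappa(p,p')=\max\bigl(m-\lfloor|p-p'|/r\rfloor,\,0\bigr).\]
This depends only on the difference of the levels and the relative order of the letters. For a multiset $\nu=\{p_1,\dots,p_n\}$ of sites, let $\nu_p$ be the multiplicity of $p$, and let $e(\nu)=\sum_{i<j}\kappa(p_i,p_j)$.

\begin{thm}[Haiman \cite{H01,H02}, Carlsson--Mellit \cite{CM}]\label{thm:input}
We have
\begin{equation}\label{eq:input}
\Frob_{q,t}(\sgn^m\otimes J_n)=\sum_{|\nu|=n}t^{e(\nu)}\prod_p\frac{v_p^{\nu_p}}{(t;t)_{\nu_p}}.
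\end{equation}
\end{thm}

This statement combines three results. By \cite[Corollary 3.8.3]{H01}, $J_n$ is the $m$th power of the ideal generated by the alternating polynomials in $\bx,\by$. By the vanishing theorem of \cite{H02}, $\sgn^m\otimes J_n$ is the only cohomology of the $m$th twist of the Procesi bundle. Its Frobenius character is therefore
\[\nabla^mh_n\Bigl[\frac{X}{(1-q)(1-t)}\Bigr]=\nabla^{m+1}e_n\Bigl[\frac{X}{(1-q)(1-t)}\Bigr].\]
Finally, \cite[Theorem A]{CM} is a combinatorial formula for $\nabla^ke_n[XY/((1-q)(1-t))]$. At $k=m+1$ and $Y=1$ it is \eqref{eq:input}, up to exchanging $q$ with $t$ and reversing the alphabet.

\section{Diagonals together with the origin}\label{sec:origin}

We need the analogue of Theorem \ref{thm:input} for $\tilde J_n$. To obtain it, we read \eqref{eq:input} as a description of leading terms. Leading terms of this kind also arise from the pavings of affine Springer fibers \cite{Kiv}.

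\begin{prop}\label{prop:origin}
The ideals $J_n$ and $\tilde J_n$ are free $\CC[\by]$-modules. The series $\Frob_{q,t}(\sgn^m\otimes\tilde J_n)$ is obtained from \eqref{eq:input} by replacing $v_p$ with $tv_p$ for $0\leq p<r$.
\end{prop}

\begin{proof}
Fix letters $c_1,\dots,c_n$, and let $G\subset S_n$ be the stabilizer of this word. Call a polynomial $f$ \textit{isotypic} if $\pi f=\sgn(\pi)^mf$ for all $\pi\in G$. An exponent $a\in\NN^n$ determines sites $p_i=ra_i+c_i$, and the multiset $\nu(a)=\{p_1,\dots,p_n\}$ determines the $G$-orbit of $a$. We say that $b$ is \textit{higher} than $a$ if the increasing list of elements of $\nu(b)$ is lexicographically smaller than that of $\nu(a)$.

Let $f=\sum_ag_a(\by)\bx^a$ be homogeneous in $\bx$. We say that $a$ is \textit{leading} in $f$ if $g_a\neq0$ and $g_b=0$ for all higher $b$. Put
\[\delta_a=\prod_{i<j}(y_i-y_j)^{\kappa(p_i,p_j)}.\]

We claim that if $f\in J_n$ and $a$ is leading, then $\delta_a$ divides $g_a$. Fix $i<j$ and let $k=\lfloor|p_i-p_j|/r\rfloor$. Let $f^\circ$ be the sum of the terms of $f$ with exponent on the line $a+\mathbb Z(e_i-e_j)$. The ideal $L_{ij}$ is homogeneous for the grading by such lines, so $f^\circ\in L_{ij}$. Along the line, $p_i+p_j$ is constant and $p_i-p_j$ changes in steps of $2r$. An exponent with a larger value of $|p_i-p_j|$ is higher than $a$. So $f^\circ$ is supported on $k+1$ consecutive exponents, and it is a monomial in $\bx$ times a form of degree $k$ in $x_i,x_j$ over $\CC[\by]$. Since $L_{ij}$ is primary, this form lies in $L_{ij}$. It is therefore divisible by $(y_i-y_j)^{\max(m-k,0)}$, which proves the claim.

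The stabilizer $G_a\cong\prod_pS_{\nu(a)_p}$ acts on $\delta_a$ by $\sgn^m$. If $f$ is isotypic, then $g_a\in\delta_a\CC[\by]^{G_a}$, and $g_a$ determines the coefficients on the rest of the orbit of $a$. Filtering by orbits, we find that the Hilbert series of the isotypic part of $J_n$ is coefficientwise at most the coefficient of $u_{c_1}\cdots u_{c_n}$ on the right side of \eqref{eq:input}. Equality holds by Theorem \ref{thm:input}. We conclude:
\begin{itemize}
\item[$(*)$] for each $a$ and each nonzero $h\in\CC[\by]^{G_a}$, there is an isotypic $f\in J_n$ in which $a$ is leading and $g_a=h\delta_a$.
\end{itemize}

Now put $\tilde\delta_a=\delta_a\prod_{j:\,a_j=0}y_j$. If $f\in\tilde J_n$, then $y_j$ divides $g_a$ whenever $a_j=0$. Hence leading coefficients in $\tilde J_n$ are divisible by $\tilde\delta_a$. We show that $(*)$ holds for $\tilde J_n$ with $\tilde\delta_a$ in place of $\delta_a$.

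Add an index $n+1$ carrying a new letter, smaller than all the others. Apply $(*)$ to $J_{n+1}$, the polynomial $h$, and the exponent
\[a'=(a_1+m-1,\dots,a_n+m-1,\,0).\]
In the resulting polynomial set $x_{n+1}=y_{n+1}=0$, and call the result $f'$. The value of $\kappa$ between the indices $j$ and $n+1$ is $\max(1-a_j,0)$, so the coefficient of $\bx^{a'}$ in $f'$ is $h\tilde\delta_a$.

In every exponent that survives in $f'$, the index $n+1$ occupies the smallest site. No such exponent is higher than $a'$, so its second smallest site has level at least $m-1$. Thus $f'=(x_1\cdots x_n)^{m-1}f$ for an isotypic polynomial $f$, in which $a$ is leading with coefficient $h\tilde\delta_a$. We have $f\in J_n$ because each $L_{ij}$ is primary. We have $f\in L_{0j}$ because $f'\in(x_j,y_j)^m$.

This proves $(*)$ for $\tilde J_n$, and the character formula follows. For freeness, take all the letters distinct. In each $\bx$-degree, both ideals then have finite filtrations whose quotients are principal ideals of $\CC[\by]$.
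\end{proof}

\section{Trivariate coinvariants and the chamber module}\label{sec:chamber}

For $\sigma\in S_n$, let $C_\sigma$ be the chamber $0<z_{\sigma_1}<\dots<z_{\sigma_n}$ in $\RR^n$.

\begin{defn}\label{def:M}
The \textit{chamber module} $M_n^{(m)}$ is the $\CC[\bx,\by]$-module with generators $[\sigma]$, $\sigma\in S_n$, of degree zero, and the following relations:
\begin{enumerate}
\item $L_{0j}\,[\sigma]=0$ if $\sigma_1=j$;
\item $L_{ij}\,([\sigma]-[\sigma'])=0$ if $C_\sigma$ and $C_{\sigma'}$ share a facet in the hyperplane $z_i=z_j$.
\end{enumerate}
The group $S_n$ acts by $\pi\cdot g[\sigma]=\sgn(\pi)^{m-1}(\pi g)[\pi\sigma]$.
\end{defn}

\begin{ex}
Let $n=2$ and $m=1$. The relations are
\[x_1[12]=0,\qquad x_2[21]=0,\qquad x_2[12]+x_1[21]=0,\]
together with the same three in $y$. The module has the basis $[12]$, $[21]$, $x_2[12]$, $y_2[12]$. It consists of one trivial and three sign representations, as does $\TR_2$.
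\end{ex}

Write $E=\mathcal A^{m-1}$. The operator $D_f$ of \eqref{eq:D} is multiplication by an invariant polynomial minus the invariant derivation $\sum_jf_j\,\partial/\partial z_j$. An invariant derivation preserves the alternating polynomials, so $D_f$ preserves $E$. Let $E'$ be the span of the $D_f(g)$ with $f(0,0,0)=0$ and $g\in E$, and put
\[Q_n^{(m)}=\sgn^{m-1}\otimes\,E/E'.\]
This is a bigraded $\CC[\bx,\by]$-module with an action of $S_n$, and $Q_n^{(1)}=Q_n$.

\begin{lemma}\label{lem:degenerate}
As a bigraded $S_n$-module, $Q_n^{(m)}$ is isomorphic to a submodule of $\TR_n^{(m)}$.
\end{lemma}

\begin{proof}
Let $\gr E'\subset E$ be the span of the components of top $\bz$-degree of the elements of $E'$. When $f$ is a monomial and $g$ is homogeneous in $\bz$, the top component of $D_f(g)$ is $\sum_jf_jg$. So $\gr E'\supset IE$, and $E/\gr E'$ is a quotient of the finite-dimensional space $E/IE$. It is also the associated graded space of $E/E'$. The lemma follows by complete reducibility.
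\end{proof}

\begin{prop}\label{prop:stokes}
The formula
\[\Phi(g)=\sum_{\sigma\in S_n}\Bigl(\int_{C_\sigma}g(\bx,\by,\bz)\,e^{-z_1-\dots-z_n}\,d\bz\Bigr)[\sigma]\]
defines an $S_n$-equivariant surjection $Q_n^{(m)}\to M_n^{(m)}$ of bigraded $\CC[\bx,\by]$-modules.
\end{prop}

\begin{proof}
The integrals are taken coefficientwise in $\bx$ and $\by$, so $\Phi$ is bigraded and $\CC[\bx,\by]$-linear. It is equivariant because the weight $\rho=e^{-z_1-\dots-z_n}$ is symmetric.

We check that $\Phi(D_f(g))=0$ for $g\in E$. Put $G_j=f_jg$. Then
\[D_f(g)\,\rho=-\sum_j\frac{\partial}{\partial z_j}(G_j\rho).\]
By the divergence theorem, the integral over $C_\sigma$ is a sum of integrals over the facets of $C_\sigma$. There is no contribution from infinity, since $\rho$ decays exponentially.

On a facet in $z_j=0$ we have $\sigma_1=j$, and the integrand is a constant multiple of $f(x_j,y_j,0)\,g\rho$. Since $f$ has no constant term, the integral lies in $L_{0j}$. It contributes zero by relation (1).

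On a facet in $z_i=z_j$, the integrand is a constant multiple of $(f_i-f_j)\,g\rho$. The ideal $(x_i-x_j,\,y_i-y_j,\,z_i-z_j)$ contains both $f_i-f_j$ and $\mathcal A$, so its $m$th power contains $(f_i-f_j)g$. The integral therefore lies in $L_{ij}$. It occurs with opposite signs for the two chambers that share the facet, and so contributes zero by relation (2).

For surjectivity, let $\Delta=\prod_{i<j}(z_i-z_j)$, so that $\Delta^{m-1}\CC[\bz]\subset E$. The restrictions of $\Delta^{m-1}$ to the $n!$ chambers are linearly independent in $L^2([0,\infty)^n,\rho\,d\bz)$. Polynomials are dense in this space, by the completeness of the Laguerre polynomials. Hence the functionals $h\mapsto\int_{C_\sigma}h\Delta^{m-1}\rho\,d\bz$ on $\CC[\bz]$ are linearly independent, and each $[\sigma]$ lies in the image of $\Phi$.
\end{proof}

\section{Resolution of the chamber module}\label{sec:resolution}

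A \textit{face} is an ordered set partition $F=(B_0|B_1|\cdots|B_k)$ of $\{0,1,\dots,n\}$ with $0\in B_0$. We identify it with the $k$-dimensional open cone of points $\bz$ that are constant on each block, with values $0=z_{B_0}<z_{B_1}<\dots<z_{B_k}$. These cones partition $[0,\infty)^n$. Let $J_F$ be the intersection of the $L_{ij}$ over all pairs $i,j$ in a common block. Different blocks involve different variables, so
\begin{equation}\label{eq:JF}
J_F\cong\tilde J_{|B_0|-1}\otimes J_{|B_1|}\otimes\dots\otimes J_{|B_k|}.
\end{equation}

Consider the cellular cochain complex with compact supports of this decomposition. It has a generator $[F]$ for each oriented face. Its differential sends $[F]$ to a signed sum of the faces $F'$ obtained by splitting one block of $F$ in two. Since $J_F\subset J_{F'}$, we obtain a complex of $\CC[\bx,\by]$-modules
\begin{equation}\label{eq:K}
0\to K_n\to\dots\to K_1\to K_0\to 0,\qquad K_i=\bigoplus_{\dim F=n-i}J_F\,[F].
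\end{equation}

Give each chamber the orientation of $\RR^n$. The image of $K_1$ then consists of the relations in Definition \ref{def:M}, so $H_0(K)=M_n^{(m)}$. Let $S_n$ act on $K$ by its natural action on polynomials and oriented faces, twisted by $\sgn^m$. A permutation multiplies the orientation of $\RR^n$ by its sign, so this induces the action of Definition \ref{def:M} on $H_0(K)$. The stabilizer of a face $F$ fixes it pointwise, and so acts on its summand as on $\sgn^m\otimes J_F$.

\begin{prop}\label{prop:exact}
The complex \eqref{eq:K} is a resolution of $M_n^{(m)}$.
\end{prop}

\begin{proof}
We first show that $K$ becomes exact after localizing at any prime $\mathfrak p\neq(y_1,\dots,y_n)$ of $\CC[\by]$. Let $U=\{i: y_i\notin\mathfrak p\}$, which is nonempty, and let $U'$ be its complement in $\{0,\dots,n\}$. For $i\in U$ and $j\in U'$, the ideal $L_{ij}$ localizes to the unit ideal. So $(J_F)_{\mathfrak p}$ depends only on the pair of ordered set partitions that $F$ induces on $U'$ and $U$.

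Splitting a block either leaves this pair unchanged or increases its total number of blocks. Filter $K_{\mathfrak p}$ by that number. The associated graded complex is a direct sum over pairs $(B_0|\cdots|B_k)$, $(U_1|\cdots|U_l)$, where $l\geq1$. The faces that induce a given pair partition the set
\[\{0<z_{B_1}<\dots<z_{B_k}\}\times\{0\leq z_{U_1}<\dots<z_{U_l}\}\ \cong\ \RR^{k+l-1}\times[0,\infty).\]
The corresponding summand is a fixed module tensored with the cellular cochain complex with compact supports of this set. A closed half-space has no cohomology with compact supports, so $K_{\mathfrak p}$ is exact.

By Proposition \ref{prop:origin} and \eqref{eq:JF}, the part of $K$ in a fixed $\bx$-degree is a complex of finite free graded $\CC[\by]$-modules. It has length at most $n=\operatorname{depth}\CC[\by]$, and we have just shown that its homology has finite length. By the acyclicity lemma \cite[Lemme 1.8]{PeS}, such a complex has homology only in degree zero.
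\end{proof}

For $m=1$, the Euler characteristic of $K$ brings in the charge words.

\begin{prop}\label{prop:hilb}
We have $\Hilb_{q,t}(M_n^{(1)})=\sum_{w\in S_n}q^{\charge(w)}\,T_{\Gamma(\cw(w))}(1,t)$.
\end{prop}

\begin{proof}
Take $r=n$ and $c_i=n-i$. For $a\in\NN^n$ and $p_i=na_i+c_i$, we have $\kappa(p_i,p_j)=1$ exactly when $\{i,j\}$ is an edge of $\Gamma(a)$. Apply Theorem \ref{thm:input} and Proposition \ref{prop:origin} to each factor of \eqref{eq:JF}. This gives
\[\Hilb_{q,t}(J_F)=(1-t)^{-n}\sum_{a\in\NN^n}q^{|a|}\,t^{|E_F(a)|},\]
where $E_F(a)$ is the set of edges of $\Gamma(a)$ that lie inside blocks of $F$.

Expand $t^{|E_F(a)|}=\sum_{H\subset E_F(a)}(t-1)^{|H|}$. Suppose that a set $H$ of edges has $d+1$ components on $\{0,\dots,n\}$. The faces with $H\subset E_F(a)$ then partition a copy of $[0,\infty)^d$. The sum of $(-1)^{\dim F}$ over these faces is $1$ if $d=0$, and $0$ otherwise. By Proposition \ref{prop:exact} and \eqref{eq:tutte},
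\[\Hilb_{q,t}(M_n^{(1)})=\sum_F(-1)^{n-\dim F}\Hilb_{q,t}(J_F)=\sum_{a\in\NN^n}q^{|a|}\,T_{\Gamma(a)}(1,t).\]
Lemma \ref{lem:connected} completes the proof.
\end{proof}

\begin{ex}
For $n=3$ the six terms are as follows.
\[\begin{array}{c|c|l|c}
w&\cw(w)&T_{\Gamma(\cw(w))}(1,t)&\text{spanning trees}\\ \hline
321&000&6+6t+3t^2+t^3&16\\
213&001&4+3t+t^2&8\\
231&010&2+t&3\\
132&011&2+t&3\\
312&101&1&1\\
123&012&1&1
\end{array}\]
The Hilbert series is
\[6+6(q+t)+(3q^2+4qt+3t^2)+(q^3+q^2t+qt^2+t^3),\]
and the dimension is $32=2^3\cdot4$.
\end{ex}

\begin{prop}\label{prop:iso}
For $m=1$, the map $\Phi:Q_n\to M_n^{(1)}$ is an isomorphism.
\end{prop}

\begin{proof}
The part of $\TR_n$ of $\bx$-degree zero is the coinvariant ring in $\by$ and $\bz$, which has dimension $(n+1)^{n-1}$ by \cite{H02}. By Lemma \ref{lem:degenerate}, the same part of $Q_n$ has at most this dimension. The same part of $M_n^{(1)}$ has exactly this dimension, by Proposition \ref{prop:hilb} and Cayley's formula, because $\Gamma(0\cdots0)$ is complete. So the surjection $\Phi$ is bijective in $\bx$-degree zero. By symmetry it is also bijective in $\by$-degree zero, and hence in total $(\bx,\by)$-degree at most one.

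Let $\epsilon_\sigma\in Q_n$ be the element of degree zero that maps to $[\sigma]$. These elements span the image of $\CC[\bz]$, so they generate $Q_n$ over $\CC[\bx,\by]$. The relations of Definition \ref{def:M} are generated in degree one, so the $\epsilon_\sigma$ satisfy them. Therefore $[\sigma]\mapsto\epsilon_\sigma$ defines an inverse of $\Phi$.
\end{proof}

\section{Character of the chamber module}\label{sec:character}

For the moment, treat the $v_p$ as independent variables, and put
\[Z=\sum_\nu(-1)^{|\nu|}\,t^{e(\nu)}\prod_p\frac{v_p^{\nu_p}}{(t;t)_{\nu_p}},\]
where $\nu$ runs over all finite multisets of sites. Let $\theta_p$ be the substitution $v_p\mapsto tv_p$.

In the Euler characteristic of \eqref{eq:K}, each block $B_i$ carries the sign $(-1)^{|B_i|-1}$. Summed over all sizes, the block $B_0$ contributes $\theta_0\cdots\theta_{r-1}Z$ by Proposition \ref{prop:origin}. Each later block contributes $1-Z$ by Theorem \ref{thm:input}. Summing over the number of blocks gives
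\begin{equation}\label{eq:ratio}
\sum_{n\geq0}\Frob_{q,t}(M_n^{(m)})=\frac{\theta_0\cdots\theta_{r-1}Z}{Z}\bigg|_{v_{ra+c}=q^au_c},
\end{equation}
where $M_0^{(m)}=\CC$. Let $\mathcal F\in\CC[[u_0,\dots,u_{r-1}]]$ be the value of \eqref{eq:ratio} at $q=t=1$. We read the subscripts of the $u$'s modulo $r$.

\begin{lemma}\label{lem:system}
We have $\mathcal F=Y_0Y_1\cdots Y_{r-1}$, where the power series $Y_p$ are determined by
\begin{equation}\label{eq:system}
Y_p=1\quad(p<0),\qquad Y_p=1+u_p\prod_{k=1}^m\ \prod_{|p'-p|<kr}Y_{p'}\quad(p\geq0).
\end{equation}
\end{lemma}

\begin{proof}
Comparing coefficients shows that
\[\theta_pZ-Z=v_p\Bigl(\prod_{p'\geq0}\theta_{p'}^{\kappa(p,p')}\Bigr)Z.\]
Put $Y_p=\theta_pZ/Z$ and divide this identity by $Z$. Any ratio $\theta_{p_1}\cdots\theta_{p_s}Z/Z$ is the product of the series $\theta_{p_1}\cdots\theta_{p_{i-1}}Y_{p_i}$ over $1\leq i\leq s$. By induction on the degree in the $v$'s, each homogeneous component of $Y_p$ is a polynomial in $t$ and finitely many $v$'s.

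We may therefore set $t=1$ and $v_p=u_p$, after which the $\theta$'s act trivially. Since $\kappa(p,p')$ is the number of $k\in\{1,\dots,m\}$ with $|p-p'|<kr$, we obtain \eqref{eq:system} and the formula for $\mathcal F$.
\end{proof}

The terms of $Y_p$ of a given degree involve only the equations at bounded distance from $p$. So as $p\to\infty$ in a residue class $c$ modulo $r$, the series $Y_p$ converges coefficientwise to a limit $\bar Y_c$. Put $W=(\bar Y_0\cdots\bar Y_{r-1})^{m+1}$. The range $|p'-p|<kr$ meets the class of $p$ exactly $2k-1$ times, and every other class $2k$ times. Hence
\begin{equation}\label{eq:bulk}
\bar Y_c^{\,m}(\bar Y_c-1)=u_cW^m.
\end{equation}
The system \eqref{eq:system} has a conserved quantity, which expresses $\mathcal F$ through these limits.

\begin{lemma}\label{lem:conserved}
Let $\Xi=\sum_{c=0}^{r-1}(1-\bar Y_c^{-1})$. Then $\mathcal F=W(1-m\Xi)$.
\end{lemma}

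\begin{proof}
Let $P_j=\prod_{i<j}Y_i$ and $N=(m+1)r$, and put
\[A_j=P_{j+N-1}/P_j,\qquad B_j=P_{j+N}/P_j.\]
The double product in \eqref{eq:system} is $\Omega_p=\prod_{k=1}^mP_{p+kr}/P_{p-kr+1}$. Since $u_{p+r}=u_p$, we have $(Y_{p+r}-1)\Omega_p=(Y_p-1)\Omega_{p+r}$ for $p\geq0$. After cancellation this reads
\[(Y_{p+r}-1)\frac{P_{p+r}}{P_{p-mr+1}}=(Y_p-1)\frac{P_{p+N}}{P_{p+1}}.\]
With $j=p-mr+1$, it says that $B_j-A_j=B_{j+mr-1}-A_{j+mr}$. Therefore
\[\sum_{i=0}^{mr-1}A_{j+i}-\sum_{i=0}^{mr-2}B_{j+i}\]
takes the same value for all $j\geq1-mr$.

For $i<0$ we have $B_i=A_{i+1}$, so the value at $j=1-mr$ is $A_{1-mr}=P_r=\mathcal F$. As $j\to\infty$ we have $B_j\to W$, while $A_j=B_{j-1}/Y_{j-1}$ for all $j$. So the value also equals
\[mW\sum_c\bar Y_c^{-1}-(mr-1)W=W(1-m\Xi).\qedhere\]
\end{proof}

\begin{prop}\label{prop:character}
The character of $M_n^{(m)}$ is $\chi_n^{(m)}$.
\end{prop}

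\begin{proof}
Let $\mathcal E=\sum_cu_c\,\partial/\partial u_c$, and put $\Lambda=\mathcal E\log W$ and $\xi_c=1-\bar Y_c^{-1}$. The logarithmic derivative of \eqref{eq:bulk} is
\[\Bigl(\frac{m}{\bar Y_c}+\frac1{\bar Y_c-1}\Bigr)\mathcal E\bar Y_c=1+m\Lambda.\]
Multiply by $\xi_c$ and add $m\,\mathcal E\xi_c=m\bar Y_c^{-2}\,\mathcal E\bar Y_c$ to both sides. We get
\[(m+1)\,\mathcal E\log\bar Y_c=(1+m\Lambda)\xi_c+m\,\mathcal E\xi_c.\]
Summing over $c$ gives $\Lambda=(1+m\Lambda)\Xi+m\,\mathcal E\Xi$. By Lemma \ref{lem:conserved},
\[(1+m\mathcal E)\mathcal F=W\bigl((1+m\Lambda)(1-m\Xi)-m^2\mathcal E\Xi\bigr)=W.\]
So the components of degree $n$ satisfy $\mathcal F_n=W_n/(mn+1)$.

We find $W_n$ by two applications of Lagrange inversion. The power series $Y$ with $Y^m(Y-1)=s$ and $Y(0)=1$ satisfies
\[(m+1)\log Y=\sum_{k\geq1}(-1)^{k-1}\binom{(m+1)k}{k}\frac{s^k}{k}.\]
Write $\mathsf p_k$ for the power sums in the $u$'s. Then \eqref{eq:bulk} gives $W=\phi(W^m)$, where
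\[\phi(s)=\exp\Bigl(\sum_{k\geq1}(-1)^{k-1}\binom{(m+1)k}{k}\frac{\mathsf p_ks^k}{k}\Bigr).\]
The series $V=\sum_nW_ns^{mn+1}$ thus satisfies $V=s\,\phi(V^m)$, and so $W_n=\frac1{mn+1}[s^n]\,\phi(s)^{mn+1}$. We conclude that
\begin{equation}\label{eq:Fn}
\mathcal F_n=\frac{[s^n]\,\phi(s)^{mn+1}}{(mn+1)^2}=\sum_{\lambda\vdash n}\chi_n^{(m)}(\lambda)\,\frac{\mathsf p_\lambda}{z_\lambda}.
\end{equation}
Taking $r\geq n$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{prop:stokes}, $M_n^{(m)}$ is a quotient of $Q_n^{(m)}$. By Lemma \ref{lem:degenerate} and complete reducibility, it is isomorphic to an $S_n$-submodule of $\TR_n^{(m)}$. Its character is given by Proposition \ref{prop:character}, and its dimension is the value of \eqref{eq:chi} at $\lambda=(1^n)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We have $Q_n\cong M_n^{(1)}$ by Proposition \ref{prop:iso}. The three assertions are now Proposition \ref{prop:character}, Lemma \ref{lem:degenerate} and Proposition \ref{prop:hilb}.
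\end{proof}

\section{Antisymmetric part}\label{sec:antisym}

For an $S_n$-module $V$, the dimension of $N_\gamma V$ is the coefficient of $u_0^{\gamma_1}\cdots u_{l-1}^{\gamma_l}$ in $\omega\Frob(V)$. For the chamber module this coefficient factors.

\begin{proof}[Proof of Corollary C]
Let $\beta(s)$ be the power series with $\beta=1+s\beta^{m+1}$. By Lagrange inversion,
\[(m+1)\log\beta=\sum_{k\geq1}\binom{(m+1)k}{k}\frac{s^k}{k},\qquad
[s^k]\,\beta^{\,d}=\frac{d}{d+(m+1)k}\binom{d+(m+1)k}{k}.\]
Since $\omega\mathsf p_k=(-1)^{k-1}\mathsf p_k$, we have $\omega\phi(s)=\prod_c\beta(u_cs)^{m+1}$. Put $d=(m+1)(mn+1)$. By \eqref{eq:Fn},
\[\dim N_\gamma M_n^{(m)}=\frac1{(mn+1)^2}\prod_{i=1}^l[s^{\gamma_i}]\,\beta^{\,d}.\]
This is the stated product, and the inequality follows from Theorem A. For $\gamma=(n)$ the product simplifies to
\[\frac{m+1}{n(mn+1)}\binom{(m+1)^2n+m}{n-1}.\]
This is the number of intervals in the $m$-Tamari lattice, by Chapoton \cite{Cha} for $m=1$ and by Bousquet-M\'elou, Fusy and Pr\'eville-Ratelle \cite{BFP} in general.
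\end{proof}

\begin{ex}
For $n=1,\dots,5$, the module $Q_n$ has dimension $1$, $4$, $32$, $400$, $6912$. The sign representation occurs in it $1$, $3$, $13$, $68$, $399$ times.
\end{ex}

\begin{rem}
What is left of the conjectures is an upper bound on a single number. If $\dim\TR_n^{(m)}\leq(m+1)^n(mn+1)^{n-2}$, then $\TR_n^{(m)}\cong M_n^{(m)}$ as bigraded $S_n$-modules. In that case its character is \eqref{eq:chi}, and its bigraded Frobenius character is given by \eqref{eq:ratio}. By Theorem B, Haiman's conjecture is equivalent to the following statement, which we have not proved: the component of top $\bz$-degree of every linear combination of the polynomials $D_f(g)$ lies in $I$.
\end{rem}

\end{document}
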